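\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{On uniqueness, fixed point iterations and contact\\ in a fluid-structure interaction problem\\ without bending stiffness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two-dimensional incompressible Newtonian fluid in a periodic channel whose upper wall is a viscoelastic string. The wall equation has no fourth-order term, so a wall of finite energy is only an $H^1$ graph and need not be Lipschitz. We prove that the problem is nevertheless well posed in the energy space. Up to the first contact of the wall with the bottom, weak solutions are unique, depend continuously on the data, and are the limits of the iteration with respect to the domain geometry. We then prove that contact does occur in finite time, with no-slip conditions and without forcing, and we find the exact energy above which it is possible. Solutions on different domains are compared by vertical dilations and duality, which involves no spatial derivative of the wall.
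\end{abstract}

\noindent{\bf keywords}: fluid-structure interaction, viscoelastic string, uniqueness, non-Lipschitz boundary, fixed point method, finite-time contact, hemodynamics

\section{Introduction}

In a fluid-structure interaction problem the region filled by the fluid is one of the unknowns. This geometric nonlinearity raises three basic questions: whether a solution of finite energy is determined by its data, whether it can be computed by solving problems on known domains, and whether the domain can degenerate. For a two-dimensional channel with an elastic wall, the available answers rely on a fourth-order term in the wall equation, which keeps the wall in $H^2\subset C^{1,1/2}$.

Weak solutions were constructed up to contact in \cite{CDEG,G08,MC}, and in a setting that allows contact in \cite{CGH}. Continuous dependence on the initial data was studied by Guidoboni, Guidorzi and Padula \cite{GGP}, and weak-strong uniqueness by Schwarzacher and Sroczinski \cite{SS}. Our starting point is the paper of Hundertmark \cite{H}. It treats a string with the fourth-order damping $\partial_t\partial_x^4$ and shows that the iteration with respect to the domain converges for short times. In \cite{GGP,SS,H} one solution is carried to the domain of the other by a Piola transformation. The gradient of the transformed velocity contains the second derivative of the wall.

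Grandmont and Hillairet \cite{GH} proved that a damped beam never touches the bottom of the channel. The damping was removed by Schwarzacher and Su \cite{SSu} for the regularity up to contact, and by Liu \cite{Liu} for the absence of contact. Tawri and Ward \cite{TW} obtained finite-time contact of a beam under Navier slip conditions and a prescribed outflow. For rigid bodies with the no-slip condition, collisions are excluded for smooth shapes \cite{Hil} and occur for shapes rougher than $C^{1,1/2}$ \cite{GVH}.

In this work we remove all fourth-order terms. What remains is the generalized string model, a standard wall model in hemodynamics \cite{QTV}. Local strong solutions for smooth data are known for strings \cite{Leq,GHL}, and the question of what happens without bending stiffness was left open in \cite{GH}. To our knowledge, neither the uniqueness of finite energy solutions nor the possibility of contact has been decided for this model.

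\subsection{Mathematical model}

Let $\T=\R/L\mathbb Z$, and put $\Omega(h)=\{(x,y):x\in\T,\ 0<y<h(x)\}$ for a positive function $h$. The fluid fills $\Omega(\eta(t))$, where $\eta(t,x)$ is the height of the wall. Its velocity $u$ and pressure $p$ satisfy
\begin{equation}\label{NS}
\rho(\partial_tu+u\cdot\nabla u)-\dive{\bf T}=P(t)e_2^{\perp},\qquad \dive u=0,\qquad {\bf T}=\mu(\nabla u+\nabla u^T)-p{\bf I}.
\end{equation}
Here $e_2^\perp=e_1=(1,0)^T$, $e_2=(0,1)^T$, and $P$ is a given pressure drop per unit length. The wall obeys
\begin{equation}\label{string}
\rho_w\eta_{tt}-\beta\eta_{xx}+\kappa\eta-\gamma\eta_{xxt}=-{\bf T}\,(-\eta_x,1)^T\cdot e_2\qquad\text{at }y=\eta(t,x).
\end{equation}
The constants $\rho,\mu,\rho_w,\beta,\gamma$ are positive and $\kappa\ge0$. A constant reference height and a constant external pressure can be absorbed in $p$. The no-slip and initial conditions are
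\begin{equation}\label{bc}
u(t,x,\eta(t,x))=\eta_t\,e_2,\qquad u(t,x,0)=0,\qquad (u,\eta,\eta_t)|_{t=0}=(u_0,\eta_0,\eta_1).
\end{equation}
The mean height $\bar\eta=L^{-1}\int_\T\eta\,dx$ is conserved, and the energy is
\[
E(t)=\frac\rho2\int_{\Omega(\eta(t))}|u|^2+\frac{\rho_w}2\int_\T\eta_t^2+E_{el}(\eta(t)),\qquad
E_{el}(\eta)=\frac12\int_\T\beta\eta_x^2+\kappa(\eta-\bar\eta)^2 .
\]
We always extend $u$ above the wall by $\eta_te_2$, so that $\eta_1$ becomes part of $u_0$. The space $Y_{\eta_0}$ of square integrable divergence-free initial velocities and the notion of weak solution are defined in Section~\ref{sec:weak}. A weak solution is not assumed to satisfy an energy inequality.

Our first result answers the first two questions above.

\begin{theorem}[Well-posedness in the energy space]\label{th:main}
Let $\eta_0\in H^1(\T)$ be positive, $u_0\in Y_{\eta_0}$ and $P\in L^2_{loc}([0,\infty))$. There is $T^*\in(0,\infty]$, with $\min_x\eta(t,x)\to0$ as $t\uparrow T^*$ if $T^*<\infty$, such that the following holds for every $T<T^*$.
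\begin{itemize}
\item[i)] Problem \eqref{NS}--\eqref{bc} has exactly one weak solution $(u,\eta)$ on $[0,T]$. It satisfies the energy equality, and $\partial_tu$ and $\eta_{tt}$ are square integrable on $(\tau,T)$ for all $\tau>0$.
\item[ii)] The solution depends continuously on $(u_0,\eta_0)\in L^2\times H^1$, in the norm of $L^2(0,T;L^2)\times C([0,T];H^1)$.
\item[iii)] The iteration \eqref{iter} with respect to the domain converges on the whole interval $[0,T]$. In the norm of ii), the error after $n$ steps is at most $C^n/\sqrt{n!}$.
\end{itemize}
\end{theorem}

The second result shows that the restriction to $T<T^*$ is necessary. Put
\begin{equation}\label{Estar}
E_*=\frac{L\bar\eta^2}{2}\Big(\sum_{n\in\mathbb Z\setminus\{0\}}\frac1{\beta(2\pi n/L)^2+\kappa}\Big)^{-1}.
\end{equation}
For $\kappa=0$ this equals $6\beta\bar\eta^2/L$.

\begin{theorem}[Contact and its energy threshold]\label{th:contact}
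Let $P=0$ and fix the mean height $\bar\eta>0$.
\begin{itemize}
\item[i)] If $E(0)\le E_*$, then $T^*=\infty$.
\item[ii)] For all $E>E_*$, $T>0$ and $s\in(\frac12,1)$ there are data with $\eta_0\in H^1\cap C^{0,s}$, $\eta_0>0$, $u_0\in H^1$ and $E(0)<E$ for which $T^*<T$.
\end{itemize}
\end{theorem}

Part i) is an elementary energy criterion, similar to the one used for plates in \cite{BKLM}. The main assertion is ii).

The spaces of admissible velocities are ordered by the height of the wall. Hence a vertical dilation, which does not depend on $x$, maps the velocities for one wall into those for any nearby wall. We use this map in place of the Piola transformation. A dilation of size $d$ changes a solution by $O(d^{1/2})$ in the energy norm, which is too much for uniqueness. In a duality argument two such errors are multiplied, and this gives the required $O(d)$. The half-order estimate adapts Savar\'e's difference quotient method \cite{Sav}; see also \cite{SaSc} for perturbations of the domain and \cite{GiSa} for time discretization on varying domains. The colliding solutions have a cusp. We show that the cusp survives the deformation, and then test the equations with a field adapted to the gap, as is done for rigid bodies in \cite{Hil,GVH}.

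The paper is organized as follows. Section~\ref{sec:lin} treats the problem on a given moving domain. In Section~\ref{sec:dep} we estimate the dependence of its solution on that domain. Theorem~\ref{th:main} is proved in Section~\ref{sec:fix} and Theorem~\ref{th:contact} in Section~\ref{sec:contact}. An auxiliary linear problem is solved in the appendix.

\section{Linearization with respect to the domain geometry}\label{sec:lin}

\subsection{Weak formulation}\label{sec:weak}

Fix $0<c<R/2$ and let $S=\T\times(0,R)$. We write $(\cdot,\cdot)$ for the scalar product of $L^2(S)$, and
\[
\|w\|_0=\|w\|_{L^2(S)},\qquad \|w\|_1=\|\nabla w\|_{L^2(S)},\qquad \|w\|_{p,q}=\|w\|_{L^p_y(0,R;L^q_x(\T))}.
\]
Let $h:\T\to(0,R/2]$ be continuous. The space $Y_h$ consists of the fields $w\in L^2(S)^2$ such that $w_1=0$ for $y>h(x)$ and the extension of $w$ by zero to $y<0$ is divergence-free. Above the wall such a field has the form $w=\xi_w(x)e_2$, where $\xi_w$ has mean zero. We extend $w$ to $y>R$ by the same formula. Put
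\[
V_h=\{w\in Y_h\cap H^1(S)^2:\ w=0\text{ on }y=0\},\qquad Y=Y_{R/2},\qquad V=V_{R/2}.
\]
The condition $w\in V_h$ expresses no-slip on both walls, cf.\ \cite{CDEG,CGH}. Clearly
\[
\|\xi_w\|_{L^2}\le C\|w\|_0,\qquad \|\xi_w\|_{L^\infty}+\|\xi_w\|_{H^1}+\|w\|_0\le C\|w\|_1 .
\]
We use the forms
\begin{align*}
m_h(u,w)&=\rho(u,w)+\int_\T\big(\rho_w-\rho(R-h)\big)\xi_u\xi_w,&
k(\eta,\xi)&=\int_\T\beta\eta'\xi'+\kappa\eta\xi,\\
a_h(u,w)&=\mu(\nabla u,\nabla w)+\int_\T\big(\gamma-\mu(R-h)\big)\xi_u'\xi_w',&
b(v,u,w)&=\rho(v\cdot\nabla u,w)-\frac\rho2\int_\T\xi_v\xi_u\xi_w .
\end{align*}
They are defined on the fixed spaces $Y$ and $V$, and $b(v,u,w)=-b(v,w,u)$. On $Y_h$ and $V_h$, respectively, the first two forms on the left are the physical ones:
\begin{equation}\label{phys}
m_h(u,w)=\rho\int_{\Omega(h)}u\cdot w+\rho_w\int_\T\xi_u\xi_w,\qquad
a_h(u,w)=\mu\int_{\Omega(h)}\nabla u:\nabla w+\gamma\int_\T\xi_u'\xi_w' .
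\end{equation}
Thus $m_h$ is coercive on $Y_h$ and $a_h$ on $V_h$, with constants that do not depend on $h$. The transposed gradient in ${\bf T}$ does not contribute, because $\nabla u^T:\nabla w$ vanishes above the wall and has integral zero over $S$.

We call $h\in C([0,T]\times\T)$ an \emph{admissible geometry} if
\begin{equation}\label{adm}
c\le h\le R/2,\qquad |h_t(t,x)|\le\sigma(t),\qquad \|\sigma\|_{L^2(0,T)}\le K .
\end{equation}
No regularity in $x$ beyond continuity is required.

\begin{definition}\label{def}
Let $h$ be admissible, $u_0\in Y_{h(0)}$ and $\eta_0\in H^1(\T)$. A pair $(u,\eta)$ is a \emph{weak solution on $h$} if $u\in L^\infty(0,T;Y)\cap L^2(0,T;V)$, $u(t)\in V_{h(t)}$ for a.e.\ $t$, $\eta(t)=\eta_0+\int_0^t\xi_u$, and
\begin{multline}\label{weak}
\cW(h,u;w):=\int_0^T\Big\{-m_h(u,w_t)-\frac\rho2\int_\T h_t\xi_u\xi_w+b(u,u,w)+a_h(u,w)\\
+k(\eta,\xi_w)-P\,(e_1,w)\Big\}dt-m_{h(0)}(u_0,w(0))=0
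\end{multline}
for all smooth divergence-free $w$ such that $w(T)=0$, $w=0$ near $y=0$, and $w_1=0$ near $\{y\ge h\}$. The pair is a \emph{weak solution of \eqref{NS}--\eqref{bc}} on $[0,T]$ if $\eta>0$ and it is a weak solution on $h=\eta$.
\end{definition}

For $h=\eta$ the second and third terms of \eqref{weak} add up to $-\rho\int_{\Omega(\eta)}(u\cdot\nabla w)\cdot u$. This is the usual weak formulation, and it does not depend on $c$ and $R$. For a general $h$ the coupling is linearized in the same way as in \cite{H}.

In Sections \ref{sec:lin}--\ref{sec:fix}, $C$ depends only on the physical constants, on $L,T,c,R,K$, and on bounds for $\|u_0\|_0$, $\|\eta_0\|_{H^1}$ and $\|P\|_{L^2(0,T)}$, unless stated otherwise.

\subsection{Vertical dilations}

For $1\le\lambda\le1+R/c$ and $0\le y_0\le c$ define
\[
(D_{\lambda,y_0}w)(x,y)=(\lambda w_1,w_2)\big(x,\,y_0+\lambda(y-y_0)\big),\qquad D_\lambda=D_{\lambda,0}.
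\]

\begin{lemma}\label{l:dil}
Let $h,\tilde h:\T\to[c,R/2]$ be continuous and $D=D_{\lambda,y_0}$. Then $DV_h\subset V_h$ and $\xi_{Dw}=\xi_w$. Moreover,
\begin{equation}\label{incl}
D_\lambda V_{\tilde h}\subset V_h\qquad\text{if }\ \|h-\tilde h\|_{L^\infty}\le c(\lambda-1),
\end{equation}
and for all $u,w\in V$
\begin{equation}\label{dil}
\|Dw-w\|_0\le C(\lambda-1)\|w\|_1,\qquad
|(\nabla Du,\nabla Dw)-(\nabla u,\nabla w)|\le C(\lambda-1)\|u\|_1\|w\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The map $D$ preserves the divergence constraint. The substitution $y\mapsto y_0+\lambda(y-y_0)$ maps each of the sets $\{y\le0\}$ and $\{y\ge h\}$ into itself, which gives the first two claims. In \eqref{incl} we have $\lambda h\ge\tilde h$, so $y\ge h$ implies $\lambda y\ge\tilde h$. The first bound in \eqref{dil} follows by differentiating with respect to $\lambda$. For the second we change variables. This produces factors $1+O(\lambda-1)$ and a layer of thickness at most $(\lambda-1)R$ above $y=R$, in which the integrand is $\xi_u'\xi_w'$.
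\end{proof}

\begin{lemma}\label{l:dens}
Let $h$ be admissible. For each $t$, the smooth fields of $V_{h(t)}$ that vanish near $y=0$ and have $w_1=0$ near $\{y\ge h(t)\}$ are dense in $Y_{h(t)}$ and in $V_{h(t)}$. A weak solution on $h$ satisfies \eqref{weak} for all $w\in H^1(0,T;Y)\cap L^2(0,T;V)$ with $w(t)\in V_{h(t)}$ a.e.\ and $w(T)=0$.
\end{lemma}

\begin{proof}
Put $\theta=\frac c2(1-\lambda^{-1})$. The field $D_{\lambda,c/2}w$ vanishes for $y<\theta$, and its first component vanishes for $y>h-\theta$. Since $h$ is uniformly continuous, a fine mollification keeps these properties with $\theta/2$ in place of $\theta$. In time we extend $w$ by zero for $t>T$ and average over later times only. Then we let $\lambda\downarrow1$. The functional $\cW(h,u;\cdot)$ is continuous on $H^1(0,T;Y)\cap L^2(0,T;V)$, because $|b(u,u,w)|\le C\|u\|_0\|u\|_1\|w\|_1$ by Ladyzhenskaya's inequality.
\end{proof}

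We call $(u,f)\in V_h\times L^2(S)^2$ a \emph{Stokes pair on $h$} if
\begin{equation}\label{pair}
\mu(\nabla u,\nabla w)=(f,w)\qquad\text{for all }w\in V_h\text{ with }\xi_w=0 .
\end{equation}
The next lemma takes the place of $H^2$ regularity for the Stokes system.

\begin{lemma}\label{l:reg}
Let $h:\T\to[c,R/2]$ be continuous, let $(u,f)$ be a Stokes pair on $h$, and put $N=\|u\|_1+\|f\|_0$. Then
\begin{equation}\label{half}
\|D_{\lambda,y_0}u-u\|_1^2\le C(\lambda-1)\|u\|_1N,\qquad \|\nabla u\|_{4,2}\le C\|u\|_1^{3/4}N^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The field $w=D_{\lambda,y_0}u-u$ is a test function in \eqref{pair}. Hence
\[
\|w\|_1^2=\|D_{\lambda,y_0}u\|_1^2-\|u\|_1^2-2\mu^{-1}(f,w),
\]
and \eqref{dil} gives the first bound.

Let $\Phi(y)=\|\nabla u(\cdot,y)\|_{L^2(\T)}$ for $y\in\R$. This function vanishes for $y<0$ and is constant for $y>R/2$. By the first bound, the difference $\Phi(y_0+\lambda(y-y_0))-\Phi(y)$ has $L^2(\R)$ norm at most $C((\lambda-1)\|u\|_1N)^{1/2}$. The substitutions with $y_0=0$ and $y_0=c$ differ by the translation $c(\lambda-1)$. Therefore
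\[
\|\Phi(\cdot+r)-\Phi\|_{L^2(\R)}\le C(r\|u\|_1N)^{1/2}\qquad\text{for }0<r\le R .
\]
Let $M_r$ denote the average over $(y,y+r)$. It maps $L^2$ to $L^4$ with norm at most $r^{-1/4}$, and $M_{r/2}\Phi-M_r\Phi=\frac12M_{r/2}(\Phi-\Phi(\cdot+r/2))$. Summing over the scales $2^{-j}r$ we get
\[
\|\Phi\|_{L^4(0,R)}\le Cr^{-1/4}\|u\|_1+Cr^{1/4}(\|u\|_1N)^{1/2}.
\]
The choice $r=R\|u\|_1/N$ gives the second bound.
\end{proof}

This suffices to control the convective term. For $v\in V$ we have the one-dimensional inequalities $\|v(y)\|_{L^\infty(\T)}^2\le C\|v(y)\|_{L^2(\T)}\|v(y)\|_{H^1(\T)}$ and $\|v\|_{\infty,2}^2\le2\|v\|_0\|v\|_1$. They yield
\begin{equation}\label{aniso}
\|v\|_{4,\infty}\le C\|v\|_0^{1/4}\|v\|_1^{3/4}.
\end{equation}
H\"older's inequality and the identity $b(w,v,z)=-b(w,z,v)$ give
\begin{equation}\label{conv}
|b(v,z,w)|+|b(w,v,z)|\le C\big(\|v\|_{4,\infty}\|\nabla z\|_{4,2}+\|v\|_0\|z\|_1\big)\|w\|_0 .
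\end{equation}
By \eqref{aniso}, $\|v\|_{4,\infty}\in L^{8/3}(0,T)$ whenever $v\in L^\infty(0,T;Y)\cap L^2(0,T;V)$.

\subsection{Existence of a weak solution}

Let $h$ be admissible and $I=(t_0,t_1)\subset(0,T)$. We denote by $X(I)$ the space of fields $z$ with $z(t)\in V_{h(t)}$ and finite norm
\[
\|z\|_{X(I)}=\|z_t\|_{L^2(I;Y)}+\|z\|_{L^\infty(I;V)}+\big\|\,\|\nabla z\|_{4,2}\big\|_{L^8(I)} .
\]
The following linear result is proved in the appendix.

\begin{proposition}\label{p:lin}
Let $B(t)$ be a measurable family of linear operators with
\[
\|B(t)z\|_0\le g_1(t)\|z\|_1+g_2(t)\|\nabla z\|_{4,2},\qquad g_1\in L^2(I),\quad g_2\in L^{8/3}(I).
\]
Let $z_0\in V_{h(t_0)}$, $F\in L^2(I\times S)^2$ and $G\in H^{-1}(\T)$. There is a unique $z\in X(I)$ with $z(t_0)=z_0$ such that, for a.e.\ $t$ and all $w\in V_{h(t)}$,
\begin{equation}\label{lin}
m_h(z_t,w)+a_h(z,w)+k\Big(\int_{t_0}^t\xi_z,\xi_w\Big)+(Bz,w)=(F,w)+\langle G,\xi_w\rangle .
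\end{equation}
It satisfies $\|z\|_{X(I)}\le C(\|z_0\|_1+\|F\|_{L^2}+\|G\|_{H^{-1}})$, where $C$ also depends on the norms of $g_1$ and $g_2$.
\end{proposition}

The strong form of \eqref{weak} is the statement that, for a.e.\ $t$ and all $w\in V_{h(t)}$,
\begin{equation}\label{strong}
\cR(w):=m_h(u_t,w)+\frac\rho2\int_\T h_t\xi_u\xi_w+b(u,u,w)+a_h(u,w)+k(\eta,\xi_w)-P\,(e_1,w)=0 .
\end{equation}

\begin{theorem}\label{th:ex}
On every admissible $h$ there is a weak solution with $u\in C([0,T];Y)$ that satisfies \eqref{strong}, the energy equality
\begin{equation}\label{energy}
\frac12\Big[m_h(u,u)+k(\eta,\eta)\Big]_0^t+\int_0^ta_h(u,u)=\int_0^tP\,(e_1,u),
\end{equation}
and the bound $\|u\|_{X(\tau,T)}\le C\tau^{-1/2}$ for $0<\tau<T$. If $u_0\in V$, then $\|u\|_{X(0,T)}\le C(1+\|u_0\|_1)$. The norm of $u$ in $L^\infty(0,T;Y)\cap L^2(0,T;V)$ is bounded independently of $c$ and $K$.
\end{theorem}

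\begin{proof}
First let $u_0\in V$. Equation \eqref{strong} has the form \eqref{lin} with $G=-k(\eta(t_0),\cdot)$. By \eqref{aniso} and \eqref{conv}, the norm of $b(v,z,\cdot)$ in $L^2(I;Y)$ is at most $C|I|^{3/8}\|v\|_{X(I)}\|z\|_{X(I)}$. We move the convective term to the right-hand side and apply Proposition~\ref{p:lin} and the contraction principle. This gives a solution on an interval whose length depends only on $\|u(t_0)\|_1$, $\|\eta(t_0)\|_{H^1}$ and the fixed quantities.

The choice $w=u$ gives \eqref{energy}, and with it the last assertion of the theorem. Now we regard $u$ as the solution of the linear problem with
\[
(Bz,w)=\frac\rho2\int_\T h_t\xi_z\xi_w+b(u,z,w).
\]
By \eqref{conv}, the norms of $g_1$ and $g_2$ are controlled by $K$ and the energy. Hence $\|u\|_X\le C(1+\|u_0\|_1)$, and the solution extends to $[0,T]$.

For two such solutions on the same $h$, the difference $e=u-\tilde u$ satisfies
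\begin{equation}\label{diff}
\frac12\frac d{dt}\big[m_h(e,e)+k(\eta-\tilde\eta,\eta-\tilde\eta)\big]+a_h(e,e)=-b(e,\tilde u,e)\le C\|e\|_0\|e\|_1\|\tilde u\|_1 .
\end{equation}
Let $u_0\in Y_{h(0)}$, and approximate it by elements of $V_{h(0)}$. By \eqref{diff} and Gronwall's lemma the solutions converge in $C([0,T];Y)\cap L^2(0,T;V)$. The limit is a weak solution and satisfies \eqref{energy}. Choose $t_0\in(0,\tau)$ with $\|u(t_0)\|_1^2\le C/\tau$. By \eqref{diff} again, $u$ coincides on $(t_0,T)$ with the solution in $X(t_0,T)$ that starts from $(u(t_0),\eta(t_0))$. This proves the remaining claims.
\end{proof}

\section{Continuous dependence on the domain deformation}\label{sec:dep}

In this section we show that the solution is a Lipschitz function of the geometry, measured in the maximum norm. For two pairs $(u^1,\eta^1)$ and $(u^2,\eta^2)$ we put
\begin{equation}\label{dist}
\cE(t)=\sup_{\tau\le t}\|\eta^1(\tau)-\eta^2(\tau)\|_{H^1}^2+\int_0^t\|u^1-u^2\|_0^2\,d\tau .
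\end{equation}

\begin{theorem}[Continuous dependence on data]\label{th:dep}
Let $h^1,h^2$ be admissible and $d(t)=\|h^1(t)-h^2(t)\|_{L^\infty}$. Let $(u^1,\eta^1)$ be the solution on $h^1$ from Theorem~\ref{th:ex}, and let $(u^2,\eta^2)$ be any weak solution on $h^2$ with the same $P$. Then for $0<t\le T$
\begin{equation}\label{dep}
\cE(t)\le C\Big(\|u_0^1-u_0^2\|_0^2+\|\eta_0^1-\eta_0^2\|_{H^1}^2+d(0)^2+\int_0^t\omega(\tau)\,d(\tau)^2\,d\tau\Big),
\end{equation}
where $\omega(\tau)=\tau^{-5/4}$ and $C$ also depends on the norm of $u^2$ in $L^\infty(0,T;Y)\cap L^2(0,T;V)$. If $u_0^1\in V$, one may take $\omega=1$, with $C$ depending also on $\|u_0^1\|_1$.
\end{theorem}

\subsection{Admissible test functions}

A field that is admissible for one wall is not a test function for the other. The following lemma bounds the resulting defect.

\begin{lemma}\label{l:two}
Let $h,\tilde h:\T\to[c,R/2]$ be continuous. Let $(u,f)$ be a Stokes pair on $h$ and $(z,\tilde f)$ a Stokes pair on $\tilde h$, with $N=\|u\|_1+\|f\|_0$ and $\tilde N=\|z\|_1+\|\tilde f\|_0$. Let $\cR$ be a linear functional on $V$ that vanishes on $V_h$ and satisfies $\cR(w)=\mu(\nabla u,\nabla w)-(f,w)$ whenever $\xi_w=0$. Then
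\[
|\cR(z)|\le C\|h-\tilde h\|_{L^\infty}\big(N\|z\|_1+\|u\|_1\tilde N\big).
\]
\end{lemma}

\begin{proof}
Let $d=\|h-\tilde h\|_{L^\infty}$, $D=D_{1+d/c}$ and $\zeta=z-Dz$. By Lemma~\ref{l:dil} we have $Dz\in V_h$, $\zeta\in V_{\tilde h}$, $D\zeta\in V_h$ and $\xi_\zeta=\xi_{D\zeta}=0$. Hence $\cR(z)=\cR(\zeta)-\cR(D\zeta)$, that is,
\[
\cR(z)=\mu\big[(\nabla u,\nabla\zeta)-(\nabla Du,\nabla D\zeta)\big]+\mu\big(\nabla(Du-u),\nabla D\zeta\big)+(f,D\zeta-\zeta).
\]
By \eqref{dil}, the first and third terms are bounded by $CdN\|z\|_1$. We apply \eqref{half} to both pairs in the second term, and bound it by
\[
C\|Du-u\|_1\|\zeta\|_1\le Cd\,(\|u\|_1N)^{1/2}(\|z\|_1\tilde N)^{1/2}.
\]
Young's inequality finishes the proof.
\end{proof}

Our test function will be the solution of an adjoint problem on $h^2$. Fix $t_1\in(0,T]$, and let $F$ and $G$ lie in the unit balls of $L^2((0,t_1)\times S)^2$ and $H^{-1}(\T)$. For $w\in V$ put
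\begin{multline*}
\cR^*(w)=-m_{h^2}(z_t,w)-\frac\rho2\int_\T h^2_t\xi_z\xi_w+b(u^1,w,z)+b(w,u^2,z)+a_{h^2}(z,w)\\
+k\Big(\int_t^{t_1}\xi_z,\xi_w\Big)-(F,w)-\langle G,\xi_w\rangle .
\end{multline*}
By \eqref{conv}, the second, third and fourth terms together have the form $(Bz,w)$ with $B$ as in Proposition~\ref{p:lin}. We apply that proposition backward in time. It gives $z\in X(0,t_1)$, relative to $h^2$, such that
\begin{equation}\label{adj}
z(t_1)=0,\qquad \cR^*(w)=0\ \text{ for all }w\in V_{h^2(t)},\qquad \|z\|_{X(0,t_1)}\le C .
\end{equation}
We extend $z$ by zero for $t>t_1$. If $\xi_w=0$, then $\cR^*(w)=\mu(\nabla z,\nabla w)-(f^*,w)$ with $f^*=F+\rho z_t-Bz$. Thus $(z,f^*)$ is a Stokes pair on $h^2(t)$, and
\begin{equation}\label{Nstar}
N^*:=\|z\|_1+\|z_t\|_0+\|f^*\|_0\qquad\text{satisfies}\qquad\|N^*\|_{L^2(0,t_1)}\le C .
\end{equation}
Let $\cR^1$ be the functional \eqref{strong} of $(u^1,\eta^1)$. In the same way, $(u^1,f^1)$ is a Stokes pair on $h^1(t)$ with $f^1=Pe_1-\rho(u^1_t+u^1\cdot\nabla u^1)$. Put $N^1=\|u^1\|_1+\|u^1_t\|_0+\|f^1\|_0$. Theorem~\ref{th:ex} and \eqref{aniso} give $\|N^1\|_{L^2(\tau,T)}+\|u^1(\tau)\|_1\le C\tau^{-1/2}$. After summation over dyadic intervals we obtain
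\begin{equation}\label{None}
\int_0^T\omega^{-1}(N^1)^2\,dt\le C,\qquad \|u^1(t)\|_1^2\le C\omega(t).
\end{equation}
If $u_0^1\in V$, these bounds hold with $\omega=1$.

\subsection{Subtraction of weak formulations}

We may assume that the integral in \eqref{dep} is finite. Let $e=u^1-u^2$. We use the identities
\[
b(u^1,u^1,z)-b(u^2,u^2,z)=b(u^1,e,z)+b(e,u^2,z),\qquad
\int_0^{t_1}k\Big(\int_0^t\xi_e,\xi_z\Big)dt=\int_0^{t_1}k\Big(\int_t^{t_1}\xi_z,\xi_e\Big)dt .
\]
They give
\begin{multline*}
\cW(h^2,u^1;z)-\cW(h^2,u^2;z)=\int_0^{t_1}\big\{\cR^*(e)+(F,e)+\langle G,\xi_e\rangle\big\}dt\\
+k\Big(\eta_0^1-\eta_0^2,\int_0^{t_1}\xi_z\Big)-m_{h^2(0)}(u_0^1-u_0^2,z(0)),
\end{multline*}
where each $\cW$ is formed with the initial data of the solution in its argument. Now $\cW(h^2,u^2;z)=0$ by Lemma~\ref{l:dens}, and $\cR^*(u^2)=0$ by \eqref{adj}. Consequently
\begin{equation}\label{dual}
\int_0^{t_1}(F,e)\,dt+\Big\langle G,\int_0^{t_1}\xi_e\,dt\Big\rangle=I_0+I_1+I_2+I_3,
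\end{equation}
where
\begin{align*}
I_0&=m_{h^2(0)}(u_0^1-u_0^2,z(0))-k\Big(\eta_0^1-\eta_0^2,\int_0^{t_1}\xi_z\Big),& I_1&=\cW(h^1,u^1;z),\\
I_2&=-\int_0^{t_1}\cR^*(u^1)\,dt,& I_3&=\cW(h^2,u^1;z)-\cW(h^1,u^1;z).
\end{align*}

\subsection{Final estimate}

By \eqref{adj}, $|I_0|\le C(\|u_0^1-u_0^2\|_0+\|\eta_0^1-\eta_0^2\|_{H^1})$. Put
\[
J=\int_0^{t_1}d\,\big(N^1\|z\|_1+\|u^1\|_1N^*\big)dt .
\]
From \eqref{adj}--\eqref{None} and the Cauchy--Schwarz inequality we get $J^2\le C\int_0^{t_1}\omega d^2\,dt$.

In $I_1$ we integrate by parts in time on $(\tau,t_1)$ and let $\tau\downarrow0$, using $u^1\in C([0,T];Y)$. This gives $I_1=\int_0^{t_1}\cR^1(z)\,dt$. Lemma~\ref{l:two}, applied to $\cR^1$ and then to $\cR^*$, yields $|I_1|+|I_2|\le CJ$.

The term $I_3$ only involves the coefficients of the forms. Let $\varphi=h^2-h^1$ and $\xi=\xi_{u^1}$. After the same integration by parts in the term containing $\varphi_t$ we have
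\[
I_3=\int_0^{t_1}\!\!\int_\T\varphi\Big[\frac\rho2\big(\partial_t\xi\,\xi_z-\xi\,\partial_t\xi_z\big)+\mu\,\xi'\xi_z'\Big]dx\,dt-\frac\rho2\int_\T(\varphi\,\xi\,\xi_z)|_{t=0}\,dx .
\]
Hence $|I_3|\le C(J+d(0))$. We take the supremum over $F$ and $G$ in \eqref{dual}. Since $\int_0^{t_1}\xi_e\,dt$ is the increment of $\eta^1-\eta^2$, we obtain \eqref{dep}. Theorem~\ref{th:dep} is proved.\qed

\medskip
The choice $h^1=h^2$ gives the following consequence.

\begin{corollary}[Uniqueness on a given domain]\label{c:uniq}
The solution of Theorem~\ref{th:ex} is the only weak solution on $h$ with the given data. In particular, the constant in \eqref{dep} depends on $u^2$ only through its data.
\end{corollary}

\section{Fixed point procedure with respect to the geometry}\label{sec:fix}

We now prove Theorem~\ref{th:main}. Let $T>0$ be arbitrary, and choose $c$ and $R$ with $c<\eta_0<R/2$. Put $\Pi\eta=\min\{\max\{\eta,c\},R/2\}$. The iteration starts from $(u^0,\eta^0)=(0,\eta_0)$ and reads
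\begin{equation}\label{iter}
(u^n,\eta^n)\ \text{ is the weak solution on }\ h=\Pi\eta^{n-1}\ \text{ with data }(u_0,\eta_0).
\end{equation}
The cut-off only serves to make the early steps well defined. In Theorem~\ref{th:main} iii) it is understood that $c<\eta<R/2$ on $[0,T]\times\T$. The cut-off is then inactive for all large $n$.

We have $|\partial_t\Pi\eta^n|\le\|\xi_{u^n}\|_{L^\infty}\le C\|u^n\|_1$. By the last assertion of Theorem~\ref{th:ex}, all the geometries $\Pi\eta^n$ are admissible with the same $K$. For two pairs with $\eta^i=\eta_0+\int_0^t\xi_{u^i}$, interpolation gives
\begin{equation}\label{gain}
\|\Pi\eta^1(t)-\Pi\eta^2(t)\|_{L^\infty}^2\le C\|\eta^1(t)-\eta^2(t)\|_{L^2}\|\eta^1(t)-\eta^2(t)\|_{H^1}\le Ct^{1/2}\cE(t).
\end{equation}
Let $\cE_n$ be the quantity \eqref{dist} for the iterates with numbers $n$ and $n+1$. Theorem~\ref{th:dep} and \eqref{gain} show that
\[
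\cE_n(t)\le C\int_0^t\tau^{-3/4}\cE_{n-1}(\tau)\,d\tau,\qquad\text{and hence}\qquad \cE_n(T)\le\frac{(4CT^{1/4})^n}{n!}\,\cE_0(T).
\]
So the iterates converge to a pair $(u,\eta)$ at the rate stated in iii). By lower semicontinuity $u\in L^2(0,T;V)$, so $\Pi\eta$ is admissible. By \eqref{dep} and \eqref{gain}, the iterates also converge to the weak solution on $\Pi\eta$. Therefore $(u,\eta)$ is a weak solution on $\Pi\eta$. We call such a pair a \emph{truncated solution}.

For two truncated solutions, Theorem~\ref{th:dep} and Gronwall's lemma give
\begin{align}
\cE(T)&\le C\|u_0^1-u_0^2\|_0^2&&\text{if }\eta_0^1=\eta_0^2,\label{st1}\\
\cE(T)&\le C(\|u_0^1\|_1)\big(\|u_0^1-u_0^2\|_0^2+\|\eta_0^1-\eta_0^2\|_{H^1}^2\big)&&\text{if }u_0^1\in V.\label{st2}
\end{align}
For \eqref{st1} we used \eqref{gain}, and for \eqref{st2} the bound $d^2\le C\cE$. Any two weak solutions of \eqref{NS}--\eqref{bc} on $[0,T]$ are truncated solutions for suitable $c$ and $R$. By \eqref{st1} they coincide if their data do. Their regularity and the energy equality follow from Corollary~\ref{c:uniq}.

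A truncated solution solves \eqref{NS}--\eqref{bc} as long as $c\le\eta\le R/2$. During this time $|(e_1,u)|\le(L\bar\eta)^{1/2}\|u\|_{L^2(\Omega(\eta))}$. Hence \eqref{energy} bounds $\eta$ in $H^1(0,t;H^1)\subset C([0,t]\times\T)$, independently of $c$ and $R$. Let $T^*>0$ be the supremum of the times of existence. If $T^*<\infty$, then $\eta$ extends to an element of $C([0,T^*];H^1)$. If $\eta(T^*)$ were positive, a truncated solution with small $c$ and large $R$ would continue the solution beyond $T^*$. Thus $\min\eta(T^*)=0$. This proves i) and iii).

For ii), let $(u_0^j,\eta_0^j)\to(u_0,\eta_0)$ and $\eps>0$. By Lemma~\ref{l:dens} there is $\tilde u_0$ with $\|\tilde u_0-u_0\|_0\le\eps$ that belongs to $V_{\eta_0}$, and to $V_{\eta_0^j}$ for all large $j$. We compare the truncated solutions with the data
\[
(u_0^j,\eta_0^j),\qquad(\tilde u_0,\eta_0^j),\qquad(\tilde u_0,\eta_0),\qquad(u_0,\eta_0),
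\]
using \eqref{st1}, \eqref{st2} and \eqref{st1} in turn. The distance between the first and the last is at most $C\eps+o(1)$, with $C$ independent of $\eps$. So the truncated solutions converge, and their walls converge uniformly. If $c<\eta<R/2$ on $[0,T]\times\T$, they solve \eqref{NS}--\eqref{bc} for large $j$.\qed

\section{Contact with the bottom}\label{sec:contact}

In this section $P=0$, and we identify $\T$ with $[-L/2,L/2]$.

\subsection{The energy threshold}

Let $q_n=(\beta(2\pi n/L)^2+\kappa)^{-1}$. If $\eta=\bar\eta+\sum_{n\ne0}c_ne^{2\pi inx/L}$, then $E_{el}(\eta)=\frac L2\sum|c_n|^2/q_n$. If $\eta$ has a zero, then $\sum|c_n|\ge\bar\eta$, and the Cauchy--Schwarz inequality gives $E_{el}(\eta)\ge E_*$. Equality holds for
\[
\eta_*(x)=\bar\eta\,\Big(\sum_{n\ne0}q_n\Big)^{-1}\sum_{n\ne0}q_n\big(1-\cos(2\pi nx/L)\big).
\]
This function is nonnegative and vanishes at $0$. It is Lipschitz, since $\eta_*''$ is a measure.

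Suppose that $T^*<\infty$. Then the wall has moved, and \eqref{energy} gives
\[
E(0)\ge E_{el}(\eta(T^*))+\int_0^{T^*}a_\eta(u,u)\,dt>E_* .
\]
This proves Theorem~\ref{th:contact} i).

For ii), fix $E>E_*$ and $s\in(\frac12,1)$. A convex combination of $\eta_*$ and a multiple of $|x|^s$ gives a function $\hat\eta\in H^1\cap C^{0,s}$ with mean $\bar\eta$ such that, for some $A>0$,
\begin{equation}\label{cusp}
E_{el}(\hat\eta)<E,\qquad 4A|x|^s\le\hat\eta(x)\le A^{-1}|x|^s .
\end{equation}
Fix $R$ so large that every wall with mean $\bar\eta$ and $E_{el}\le E$ lies below $R/2$. From now on $\eps>0$ is a small parameter. \emph{Constants are independent of $\eps$ and of the minimum of the wall.} This is the case for the coercivity constants of \eqref{phys}. Let $\chi$ be a smooth function with $0\le\chi\le1$, $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. We write $\nabla^\perp=(-\partial_y,\partial_x)$ and use polar coordinates $(r,\vartheta)$ about the origin.

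\subsection{Test functions adapted to the gap}

Define
\[
\Xi(x)=\eps\,{\rm sgn}(x)\big(1-e^{-|x|/\eps}\big)\chi\Big(\frac L{4|x|}\Big),\qquad \xi=\Xi',\qquad \Lambda=\frac\gamma{\rho_w\eps^2}.
\]
Then $\xi=e^{-|x|/\eps}$ for $|x|\le L/4$. On the rest of $\T$, the functions $\xi,\xi',\xi''$ are $O(\eps)$. Hence for all $v\in H^1(\T)$
\begin{equation}\label{green}
\Big|\int_\T\big(\Lambda\rho_wv\xi+\gamma v'\xi'\big)dx-\frac{2\gamma}\eps v(0)\Big|\le\frac C\eps\|v\|_{L^2}.
\end{equation}
We need an extension of $\xi$ to the fluid whose viscous work is known up to an error that stays bounded as the gap closes.

\begin{lemma}\label{l:test}
There are a constant $c_1$ and fields $w_\delta\in V$, $0<\delta\le\eps$, with $\xi_{w_\delta}=\xi$ and
\begin{equation}\label{w1}
\|w_\delta\|_{L^\infty}+\|\partial_\delta w_\delta\|_0\le C,\qquad \|w_\delta\|_0\le C\eps^{1/2},
\end{equation}
that have the following property. Let $h\in H^1(\T)$ have mean $\bar\eta$ and satisfy $E_{el}(h)\le E$, $h(0)=\delta$ and $h\ge\delta+A|x|^s$. Then $w_\delta\in V_h$, and for all $u\in V_h$
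\begin{equation}\label{w2}
\|w_\delta\|_{L^2(\Omega(h))}\le C\eps^{3/4},\qquad
\Big|\int_{\Omega(h)}\nabla u:\nabla w_\delta-c_1\xi_u(0)\log\frac\eps\delta\Big|\le C\eps^{-1/4}\|u\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a corner flow.} In the quadrant $x,y>0$ we take the stream function of a scraping flow of Taylor's type \cite{Tay},
\[
\Psi=\frac{r}{\pi^2-4}\big(4\vartheta\sin\vartheta-2\pi(\sin\vartheta-\vartheta\cos\vartheta)\big),
\]
and extend it as an odd function of $x$. It is biharmonic in each quadrant. It satisfies $\Psi=\Psi_y=0$ on $y=0$, and $\Psi=0$, $\Psi_x=1$ on $x=0$. So in each quadrant $W=\nabla^\perp\Psi$ solves $\Delta W=\nabla q$, where $\nabla W$ and $q$ are homogeneous of degree $-1$.

Let $\mathcal A=\{\delta<r<\eps,\ y>0\}$ and $u\in V_h$. Integration by parts in the two halves of $\mathcal A$ writes $\int_{\mathcal A}\nabla u:\nabla W$ as the integral of $(\partial_nW-qn)\cdot u$ over their boundaries. On the bottom $u=0$. The segment $\{x=0,\ \delta<y<\eps\}$ lies above the wall, so $u=\xi_u(0)e_2$ on it. Its two sides contribute $c_1\xi_u(0)\log(\eps/\delta)$ with $c_1=-2\Psi_{xx}(0^+,1)$. An arc of radius $r$ contributes at most $Cr^{-1}\int_{\rm arc}|u|$. This is at most $C\|u\|_1$, by scaling and the trace and Poincar\'e inequalities in a half-disc. Thus
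\begin{equation}\label{taylor}
\Big|\int_{\mathcal A}\nabla u:\nabla W-c_1\xi_u(0)\log\frac\eps\delta\Big|\le C\|u\|_1 .
\end{equation}

\emph{Step 2: the construction.} The function $\Theta_0=\Psi/x$ is even in $x$ and is a smooth function of $\vartheta\in[0,\pi/2]$. It equals $1$ at $\vartheta=\pi/2$ and is $O(\vartheta^2)$ at $\vartheta=0$. Put
\[
\Theta=\Theta_0+\chi\Big(\frac y{A|x|^s}\Big)(1-\Theta_0),\qquad w_\delta=\nabla^\perp\big(\chi(r/\delta)\,\Xi\,\Theta\big).
\]
The stream function of $w_\delta$ equals $\Xi$ for $y\ge\delta+A|x|^s$, and it vanishes to second order on $y=0$. The cusp $\mathcal C=\{(x,y)\in S:y>A|x|^s/2\}$ satisfies $|x|\le Cy^{1/s}\le Cy$. Therefore, for $x\ne0$,
\begin{equation}\label{theta}
|\nabla^j(\Theta-\Theta_0)|\le C\,{\bf 1}_{\mathcal C}\,\frac{|x|^{1-j}}y\quad(j=0,1,2),\qquad
|\Theta|\le C,\qquad|\nabla^j\Theta|\le C\frac{|x|^{1-j}}r\quad(j=1,2).
\end{equation}
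Since $|\Xi|\le\min\{|x|,\eps\}$, we obtain
\begin{equation}\label{point}
|w_\delta|\le C\big(|\xi|+\min\{1,\eps/r\}\big),\qquad|\nabla w_\delta|\le C\big(|\xi'|+1/r\big),\qquad|\partial_\delta w_\delta|\le C\delta^{-1}{\bf 1}_{\{r<\delta\}} .
\end{equation}
Also $w_\delta=0$ for $r<\delta/2$. This proves $w_\delta\in V_h$ and \eqref{w1}.

\emph{Step 3: the estimates.} From $E_{el}(h)\le E$ we get $h\le\eps+C|x|^{1/2}$. Hence $\int h\xi^2\le C\eps^{3/2}$ and $\int h|\xi'|^2\le C\eps^{-1/2}$. Together with \eqref{point}, this gives the first bound in \eqref{w2}. It also shows that $\nabla w_\delta$ has norm at most $C\eps^{-1/4}$ in $L^2(\Omega(h)\cap\{r>\eps\})$.

In $\{r<\delta\}$ the $L^2$ norm of $\nabla w_\delta$ is bounded by $C$. The same is true in $\{r<\eps\}\setminus\Omega(h)$, where $|\nabla w_\delta|=|\xi'|\le1/\eps$. In $\mathcal A$, the field $w_\delta-W$ has the stream function $(\Xi-x)\Theta+x(\Theta-\Theta_0)$. There $|\partial_x^j(\Xi-x)|\le|x|^{2-j}/\eps$ for $j=0,1,2$, so \eqref{theta} gives
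\[
|\nabla w_\delta-\nabla W|\le C\eps^{-1}+C\,{\bf 1}_{\mathcal C}\,y^{-1}\qquad\text{in }\mathcal A .
\]
The right-hand side is bounded in $L^2(\mathcal A)$, because $\int_{\mathcal C}y^{-2}\le C\int_0^Ry^{1/s-2}dy<\infty$. The second bound in \eqref{w2} now follows from \eqref{taylor}.
\end{proof}

We choose the initial data
\[
\eta_0=(1-\eps^3)\hat\eta+\eps^3\bar\eta,\qquad u_0=-w_{\eps^3\bar\eta}\in V_{\eta_0}.
\]
By \eqref{cusp} and \eqref{w1}, $E(0)<E$ for small $\eps$. We shall prove that $T^*\le T:=\eps^{3/2}$. \emph{Assume, to the contrary, that $T^*>T$}, and put $\delta(t)=\eta(t,0)>0$.

In \eqref{energy}, the increment of the elastic energy is $\int_0^tk(\eta,\xi_u)$, and $|k(\eta,\xi_u)|\le C\|u\|_1$. Young's inequality and \eqref{w1} give, for $t\le T$,
\begin{equation}\label{small}
\|u(t)\|_0^2+\int_0^T\|u\|_1^2\le C\eps,\qquad\|\eta(t)-\eta_0\|_{H^1}\le C\eps^{5/4},\qquad\delta(t)\le C\eps^{5/4}.
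\end{equation}
Since $u_0\in V$, we have $u\in X(0,T)$. Let $w\in H^1(0,T;Y)$ with $w(t)\in V_{\eta(t)}$. From \eqref{strong} with $h=\eta$ we get
\begin{equation}\label{mom}
\frac d{dt}m_\eta(u,w)-m_\eta(u,w_t)+a_\eta(u,w)+k(\eta,\xi_w)=\rho\int_\T\xi_u^2\xi_w-\rho(u\cdot\nabla u,w).
\end{equation}
The right-hand side is bounded by $C\|u\|_0\|u\|_1\|w\|_{L^\infty}$.

\subsection{Persistence of the cusp}

The $H^1$ bound in \eqref{small} is too weak to keep the wall away from the bottom near $x=0$. The next lemma supplies the missing information.

\begin{lemma}\label{l:pers}
If $\eps$ is small, then $\eta(t,x)\ge\delta(t)+A|x|^s$ on $[0,T]\times\T$.
\end{lemma}

\begin{proof}
Let $A_1=A(L/2)^{s-1}$, so that $A|x|^s\ge A_1|x|$. Suppose that $\eta\ge A_1|x|$ on $[0,t_1]\times\T$ for some $t_1\le T$. It suffices to prove the assertion on $[0,t_1]$. Indeed, $\delta>0$, so the assumption then holds with strict inequality, and a continuity argument gives $t_1=T$.

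Put $g=e^{\beta t/\gamma}\eta-\eta_0$. By \eqref{small}, $\|g\|_{H^1}\le C\eps^{1/2}$. Hence the estimate
\begin{equation}\label{holder}
|g(t,x)-g(t,0)|\le C\eps^{1/2}|x|^\nu\qquad\text{on }[0,t_1]\times\T
\end{equation}
holds for $\nu=\frac12$. We show that if it holds for some $\nu\in[\frac12,s]$, then it holds for $\nu'=(1+\nu)/2$. Note that \eqref{holder} and \eqref{cusp} imply $|\eta-\delta|\le C|x|^\nu$.

Let $Z$ be the quadratic spline that vanishes on $(-\infty,1]$ and has
\[
Z''=8\cdot{\bf 1}_{(1,2)}-6\cdot{\bf 1}_{(2,4)}+{\bf 1}_{(4,8)} .
\]
Since $\int Z''=\int xZ''=0$, it is supported in $[1,8]$. For $0<\ell\le L/16$ put $Z_\ell(x)=\ell Z(x/\ell)$ and $y_\ell(t)=\min_{[\ell,8\ell]}\eta(t,\cdot)$. Then $y_\ell\ge A_1\ell$ and $|\dot y_\ell|\le C\|u\|_1$. The field
\[
w=e^{\beta t/\gamma}\,\nabla^\perp\Big(Z_\ell(x)\,\chi\Big(1+\frac{y-y_\ell(t)}{A_1\ell}\Big)\Big)
\]
belongs to $V_{\eta(t)}$ and satisfies $|w|\le C$ and $|\nabla w|\le C/\ell$. Its support meets $\Omega(\eta)$ in a set of area at most $C\ell^{1+\nu}$. The derivatives of the cut-off live on a set of area at most $C\ell^2$. Hence
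\[
\|\nabla w\|_{L^2(\Omega(\eta))}\le C\ell^{(\nu-1)/2},\qquad\|w_t\|_0\le C(1+\|u\|_1).
\]
We insert $w$ into \eqref{mom}. The terms with $\gamma$ and $\beta$ add up to $\gamma\frac d{dt}\int g_xZ_\ell''$. We integrate in time, use $g(0,\cdot)=0$, and bound all other terms by \eqref{small}. The result is $|\int g_xZ_\ell''|\le C\eps^{1/2}\ell^{(\nu-1)/2}$. With the notation $(\Sigma\varphi)(\ell)=\varphi(2\ell)$, this reads
\[
\big|(\Sigma-4)(\Sigma-2)(\Sigma-1)g\,(\ell)\big|\le C\eps^{1/2}\ell^{\nu'}\qquad\text{for }0<\ell\le L/16 .
\]

We conclude as in Marchaud's inequality. Let $n\in\{2,4\}$. Suppose that $|(\Sigma-n)\varphi(\ell)|\le M\ell^{\nu'}$ for $\ell\le L/16$, and $|\varphi|\le M$ on $[L/16,L/8]$. Since $2^{\nu'}<n$, iteration of the identity $n\varphi(\ell)=\varphi(2\ell)-(\Sigma-n)\varphi(\ell)$ gives $|\varphi(\ell)|\le CM\ell^{\nu'}$. We apply this twice, using $|g|\le C\eps^{1/2}$, and find $|g(2\ell)-g(\ell)|\le C\eps^{1/2}\ell^{\nu'}$. Summation over dyadic $\ell$ gives \eqref{holder} with $\nu'$ for $x>0$. The case $x<0$ is the same.

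After finitely many steps we reach \eqref{holder} with $\nu=s$. Then for small $\eps$
\[
e^{\beta t/\gamma}\big(\eta(t,x)-\delta(t)\big)=(1-\eps^3)\hat\eta(x)+g(t,x)-g(t,0)\ge2A|x|^s .
\]
Since $e^{\beta T/\gamma}\le2$, the lemma follows.
\end{proof}

\subsection{Final estimate}

By \eqref{small} and Lemma~\ref{l:pers}, Lemma~\ref{l:test} applies to $h=\eta(t)$ for every $t\le T$. We insert $w=e^{-\Lambda t}w_{\delta(t)}$ into \eqref{mom} and integrate over $(0,T)$. Here
\[
w_t=e^{-\Lambda t}\big(-\Lambda w_\delta+\dot\delta\,\partial_\delta w_\delta\big),\qquad\dot\delta=\xi_u(0),\qquad w(0)=-u_0 .
\]
From \eqref{phys}, \eqref{green}, \eqref{w2} and \eqref{small} we obtain
\[
\Lambda m_\eta(u,w_\delta)+a_\eta(u,w_\delta)=\frac{2\gamma}\eps\dot\delta+\mu c_1\dot\delta\log\frac\eps\delta+O\big(\eps^{-3/4}+\eps^{-1/4}\|u\|_1\big).
\]
By \eqref{w1}, the term $\dot\delta\,m_\eta(u,\partial_\delta w_\delta)$ and the convective terms are $O(\eps^{1/2}\|u\|_1)$. Also $k(\eta,\xi)=O(\eps^{-1/2})$. Moreover,
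\[
\int_0^Te^{-\Lambda t}dt\le C\eps^2,\qquad\int_0^Te^{-\Lambda t}\|u\|_1\,dt\le C\eps^{3/2},
\]
and the term at $t=T$ is exponentially small. Altogether,
\begin{equation}\label{final}
m_{\eta_0}(u_0,u_0)+\frac{2\gamma}\eps\int_0^Te^{-\Lambda t}\dot\delta\,dt+\mu c_1\int_0^Te^{-\Lambda t}\dot\delta\log\frac\eps\delta\,dt=O(\eps^{5/4}).
\end{equation}

The first term is at least $\rho_w\|\xi\|_{L^2}^2\ge\rho_w\eps/2$. Since $\delta>0$, integration by parts shows that the first integral is at least $-\delta(0)=-\eps^3\bar\eta$. In the second integral, $\dot\delta\log(\eps/\delta)$ is the time derivative of $\delta(1+\log(\eps/\delta))$. By \eqref{small}, this function lies between $0$ and $C\eps^{5/4}\log(1/\eps)$, however small $\delta$ becomes. Another integration by parts shows that the second integral is $O(\eps^{5/4}\log(1/\eps))$. Thus \eqref{final} implies
\[
\rho_w\eps/2\le C\eps^{5/4}\log(1/\eps),
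\]
which is false for small $\eps$. Hence $T^*\le\eps^{3/2}$, and Theorem~\ref{th:contact} is proved.\qed

\subsection*{Concluding remarks}

For a beam, the gap is bounded from below in terms of the energy, the initial gap and the time \cite{Liu}. For the string no such bound exists, even for smooth data. Indeed, the colliding data of Theorem~\ref{th:contact} can be approximated by smooth data, and Theorem~\ref{th:main} ii) applies to them.

The colliding walls constructed here are H\"older continuous with any prescribed exponent below one, but they are not Lipschitz. We have not decided whether a smooth wall can reach the bottom. The damping $\gamma>0$ is used throughout, so the undamped string is not covered. Finally, we have worked in the periodic channel of \cite{GH} with a prescribed pressure drop. The inflow, outflow and symmetry conditions of \cite{H} are not treated.

\appendix
\section{The linear problem on a given moving domain}

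We prove Proposition~\ref{p:lin}.

\emph{Step 1: a basic problem.} Let $G\in W^{1,1}(I;H^{-1})$ and $\Gamma=\|G(t_0)\|_{H^{-1}}+\|G_t\|_{L^1(I;H^{-1})}$. We first solve
\begin{equation}\label{basic}
m_h(z_t,w)+a_h(z,w)=(F,w)+\langle G,\xi_w\rangle\quad\text{for }w\in V_{h(t)},\qquad z(t_0)=z_0 .
\end{equation}
Divide $I$ into equal steps of length $\tau$ with nodes $\tau_j=t_0+j\tau$. Let $h_j=h(\tau_j)$ and $G_j=G(\tau_j)$, and let $F_j$ be the mean of $F$ over the $j$-th step. By the Lax--Milgram lemma there is $z_j\in V_{h_j}$ with
\[
\tau^{-1}m_{h_j}(z_j-z_{j-1},w)+a_{h_j}(z_j,w)=(F_j,w)+\langle G_j,\xi_w\rangle\qquad\text{for all }w\in V_{h_j}.
\]
Put $s_j=\|h_j-h_{j-1}\|_{L^\infty}/c$ and $A_j=a_{h_j}(z_j,z_j)$. By Lemma~\ref{l:dil}, the field $\tilde z_j=D_{1+s_j}z_{j-1}$ lies in $V_{h_j}$, and
\[
\xi_{\tilde z_j}=\xi_{z_{j-1}},\qquad\|\tilde z_j-z_{j-1}\|_0^2\le Cs_j^2A_{j-1},\qquad a_{h_j}(\tilde z_j,\tilde z_j)\le(1+Cs_j)A_{j-1}.
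\]
We test with $w=z_j-\tilde z_j$. The forms are coercive on $V_{h_j}$, so $2a_{h_j}(z_j,w)\ge A_j-a_{h_j}(\tilde z_j,\tilde z_j)$. Young's inequality gives
\[
\frac{\|z_j-z_{j-1}\|_0^2}{C\tau}+A_j-A_{j-1}\le C\Big(s_j+\frac{s_j^2}\tau\Big)A_{j-1}+C\tau\|F_j\|_0^2+2\langle G_j,\xi_{z_j}-\xi_{z_{j-1}}\rangle .
\]
By \eqref{adm}, $\sum(s_j+s_j^2/\tau)\le C$. Summation by parts bounds the sum of the last terms over $j\le n$ by $C\Gamma\max_{j\le n}A_j^{1/2}$. The discrete Gronwall lemma, applied to $\max_{j\le n}A_j$, yields
\[
\max_j\|z_j\|_1^2+\sum_j\tau^{-1}\|z_j-z_{j-1}\|_0^2\le C\big(\|z_0\|_1+\|F\|_{L^2}+\Gamma\big)^2 .
\]

A subsequence of the piecewise linear interpolants converges weakly in $H^1(I;Y)$ and weakly-$*$ in $L^\infty(I;V)$ to some $z$. The piecewise constant interpolants have the same limit. Since $h$ is continuous, $z(t)\in V_{h(t)}$. Let $\tilde h>0$ be a trigonometric polynomial with rational coefficients, and let $w\in V_{\tilde h}$. We may pass to the limit on compact subintervals of $\{t:h(t)>\tilde h\text{ on }\T\}$, so \eqref{basic} holds for this $w$ at almost all such $t$. There are countably many $\tilde h$, and each $V_{\tilde h}$ is separable. By Lemma~\ref{l:dens} we conclude that, for a.e.\ $t$, \eqref{basic} holds for all $w\in V_{h(t)}$.

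In particular $(z,F-\rho z_t)$ is a Stokes pair on $h(t)$. Lemma~\ref{l:reg} gives $\|\nabla z\|_{4,2}^8\le C\|z\|_1^6N^2$, and therefore
\begin{equation}\label{maxreg}
\|z\|_{X(I)}\le C\big(\|z_0\|_1+\|F\|_{L^2}+\Gamma\big).
\end{equation}
The constant is the same for all $I\subset(0,T)$. For zero data the choice $w=z$ gives $\frac d{dt}m_h(z,z)\le C\sigma\,m_h(z,z)$, so the solution is unique.

\emph{Step 2: the lower-order terms.} For $\tilde z\in X(I)$, solve \eqref{basic} with $F-B\tilde z$ and $G-k(\int_{t_0}^t\xi_{\tilde z},\cdot)$ in place of $F$ and $G$. By \eqref{maxreg} and H\"older's inequality, the affine map $\tilde z\mapsto z$ has Lipschitz constant at most
\[
C\big(\|g_1\|_{L^2(I)}+\|g_2\|_{L^{8/3}(I)}+|I|\big).
\]
We divide $I$ into subintervals on which this number is at most $\frac12$. Their number is bounded in terms of $T$ and the norms of $g_1$ and $g_2$. On each of them the contraction principle gives a unique solution, the earlier part of the time integral in \eqref{lin} being included in $G$. The estimate follows by induction over the subintervals.\qed

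\end{document}
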